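\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lem}[theo]{Lemma}

\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{step}{Step}
\newtheorem{claim}{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\LL}{\operatorname{L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Prime factors from lattices in $\SL_3$]{The ${\rm II_1}$ factors of lattices in $\SL_3(\R)$ are prime}
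\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group factor $\LL(\SL_3(\Z))$ is prime. More generally, if $\Gamma$ is a Zariski dense discrete subgroup of $\SL_3(\R)$ or $\SL_3(\C)$, then no crossed product by a probability measure preserving action of $\Gamma$ is a tensor product of two ${\rm II_1}$ factors. The proof rests on an asymptotic orthogonality estimate in which the projective plane takes the place of the set of first letters of reduced words.
\end{abstract}

\subjclass[2020]{46L10; 46L36; 22E40; 37A20}

\keywords{Prime factors; Higher rank lattices; Asymptotic orthogonality; Boundary actions}

\maketitle

\section{Introduction}

A ${\rm II_1}$ factor is {\em prime} if it is not isomorphic to a tensor product of two ${\rm II_1}$ factors. Popa \cite{popa-orthogonal} proved that free groups on uncountably many generators have prime factors, and Ge \cite{ge} obtained the separable free group factors using free entropy.

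Ozawa's solidity theorem \cite{ozawa} gives primeness of $\LL(\Gamma)$ for every icc hyperbolic group and every icc lattice in a rank one simple Lie group. Other approaches were found by Popa \cite{popa-gap} and Peterson \cite{peterson}. Drimbe, Hoff and Ioana \cite{DHI} then treated irreducible lattices in products of rank one groups. For lattices in {\em simple} Lie groups of higher rank, primeness is the first half of \cite[Problem V]{ioana}, and to our knowledge no case of it has been settled. The basic example $\SL_3(\Z)$ has property (T) and is not bi-exact \cite{sako}. Two related facts are known for such lattices. Zimmer \cite{zimmer} showed that their orbit equivalence relations do not split as products. Boutonnet, Ioana and Peterson \cite{BIP} showed that they are properly proximal, and deduced that their factors have no weakly compact Cartan subalgebra.

In this paper we solve the primeness problem for $\SL_3$.

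\begin{theorem}
Let $\K$ be $\R$ or $\C$ and let $\Gamma < \SL_3(\K)$ be a Zariski dense discrete subgroup. Let $\Gamma \curvearrowright \Omega$ be a measure preserving action on a standard probability space, possibly reduced to a point. Then $\LL^\infty(\Omega) \rtimes \Gamma$ is not a tensor product of two ${\rm II_1}$ factors.
\end{theorem}

Our starting point is Popa's asymptotic orthogonality argument \cite[Lemma 2.1]{popa-amenable}, as adapted to free Bogoljubov crossed products by Houdayer \cite[Section 3]{houdayer}. There, one first uses the dynamics to discard the words whose extreme letters could cancel in a product. In what remains, a product begins with the first letter of its left factor, and products taken in opposite orders are orthogonal. For a matrix $h$, we replace the first and last letters by the top left and right singular directions $h^+$ and $h^-$, which are points of the projective plane $X$. Absence of cancellation becomes transversality.

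This raises two difficulties. First, the beginnings that we need to tell apart are states on ${\rm C}(X) \rtimes \Gamma$, and they may be orthogonal although they induce the same measure on $X$. We therefore separate them by elements of the crossed product instead of subsets of $X$. Second, once the Fourier series of two bounded elements have been truncated, their product is a priori controlled only in $\LL^1$. We show that it is bounded in $\LL^2$ when the truncations are transverse and the left factor is supported near a wall of the Weyl chamber (see Theorem \ref{theorem-AO}). Matrices near this wall contract most of $X$ almost conformally, so that their shadows are nested, like cylinders in a tree. Elements that commute with a nonamenable subfactor do concentrate near the walls, and this is how the estimate applies to tensor products.

Several ingredients come from earlier work. The boundary pieces defined by singular value gaps are those of \cite{BIP}. The use of centralizers of states on boundary crossed products follows Boutonnet and Carderi \cite[Section 3]{BC}. The proof of the $\LL^2$ bound is modelled on Cotlar's identity \cite{cotlar} and its free version by Mei and Ricard \cite{MR}, whose inequalities were applied to products in ultrapowers by Houdayer and Ioana \cite{HI}.

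Since lattices are Zariski dense, the theorem has the following consequence.

\begin{corollary}
Let $\Gamma < \SL_3(\R)$ be a lattice, for instance $\Gamma = \SL_3(\Z)$. Then $\LL(\Gamma)$ is a prime ${\rm II_1}$ factor, and so is $\LL^\infty(\Omega) \rtimes \Gamma$ for every free ergodic probability measure preserving action $\Gamma \curvearrowright \Omega$. The same holds for all amplifications of these factors.
\end{corollary}

In particular, $\LL(\SL_3(\Z))$ is not stably isomorphic to $\LL(\SL_3(\Z) \times \SL_3(\Z))$. Our argument uses that the walls of the Weyl chamber are half-lines and are exchanged by inversion. It does not cover $\SL_n$ for $n \geq 4$.

\section{Preliminaries}

Throughout, $V = \K^3$ with its usual inner product, $G = \SL(V)$, and $\Gamma < G$ is a Zariski dense discrete subgroup. Inner products are linear in the first variable.

\subsection{Singular values and the projective plane}

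Let $X$ be the projective plane of $V$ and $\cF$ the space of full flags, each with a Riemannian distance $d$. We represent points of $X$ by unit vectors. We write $|\cdot|$ both for the norm of $V$ and for the Hilbert--Schmidt norm of $\End(V)$.

For every nonzero $A \in \End(V)$, fix a singular value decomposition $A = \sum_{i=1}^3 s_i(A) \langle \, \cdot \, , v_i' \rangle v_i$, where $(v_i)$ and $(v_i')$ are orthonormal bases and $s_1 \geq s_2 \geq s_3 \geq 0$. Put $A^+ = v_1$ and $A^- = v_1'$, and let $A^\cF$ be the flag $\K v_1 \subset \K v_1 + \K v_2$. On $G$, define $\alpha = s_1/s_2$ and $\beta = s_2/s_3$. Since $s_1 s_2 s_3 = 1$, we have
\begin{equation}\label{singular}
s_1^3 = \alpha^2 \beta, \qquad s_1 s_2^2 = s_1^{-1} s_3^{-2} = \beta, \qquad \alpha(h^{-1}) = \beta(h).
\end{equation}
In particular, $\{h \in \Gamma : \alpha(h) \leq t, \ \beta(h) \leq t\}$ is finite for every $t$. For fixed $g, g' \in G$, replacing $h$ by $g h g'$ changes each $s_i(h)$, and hence $\alpha(h)$ and $\beta(h)$, by a factor bounded above and below independently of $h$.

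\begin{lem}\label{equivariance}
Fix $g, g' \in G$. As $\alpha(h) \to \infty$, we have
$$d((g h g')^+, g h^+) \to 0 \quad \mbox{and} \quad d((g h)^-, h^-) \to 0.$$
As $\min(\alpha(h), \beta(h)) \to \infty$, we have $d((g h g')^\cF, g h^\cF) \to 0$.
\end{lem}

\begin{proof}
By compactness, we may assume that $h/s_1(h)$ tends to an operator $A$, necessarily of rank one. Then $h^+ \to \operatorname{im} A$ and $h^- \to (\ker A)^\perp$. The first two limits follow because $g A g'$ has image $g \operatorname{im} A$ and $g A$ has the same kernel as $A$. For the last one, apply the same argument to $\wedge^2 h$, whose two largest singular values have ratio $\beta(h)$.
\end{proof}

The next lemma is a standard argument of Furstenberg (compare \cite{furstenberg}).

\begin{lem}\label{contraction}
For every $q \in X$, there is $p \in X$ with $\langle p, q \rangle \neq 0$ such that
$$\sup_{\gamma \in \Gamma} \, (\gamma_\ast \nu)(U) = 1$$
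for every neighborhood $U$ of $p$ and every Borel probability measure $\nu$ on $X$. Moreover, $X$ carries no $\Gamma$-invariant probability measure.
\end{lem}

\begin{proof}
As $\Gamma$ is infinite, (\ref{singular}) provides $h_n \in \Gamma$ with $\alpha(h_n) \to \infty$. We may assume that $h_n / s_1(h_n)$ tends to a rank one operator $A$. After multiplying the sequence on the left by a fixed element of $\Gamma$, we may also assume that $p = \operatorname{im} A$ is not orthogonal to $q$. Let $L \subset X$ be the projective line defined by $\ker A$. Then $h_n \xi \to p$ for all $\xi \in X \setminus L$.

The set of $g \in G$ such that $g L$ avoids a given finite set is nonempty and Zariski open. So we can choose $g_1, g_2, \dots \in \Gamma$ inductively in such a way that the lines $g_i L$ are distinct and no three are concurrent. Then $\sum_i \nu(g_i L) \leq 2$, while
$$\liminf_n \, ((h_n g_i^{-1})_\ast \nu)(U) \geq 1 - \nu(g_i L).$$
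This proves the first assertion. An invariant probability measure would thus be $\delta_p$, but a Zariski dense subgroup fixes no point of $X$.
\end{proof}

We shall separate variables by means of the following fact.

\begin{lem}\label{expansion}
Let $D$ be a compact subset of a smooth manifold $W$, let $N > \dim W$, and fix a ${\rm C}^N$-norm on functions supported in $D$. There are a summable sequence $\lambda_i \geq 0$ and continuous functions $e_i$ on $W$ with $|e_i| \leq 1$, such that every smooth function $F$ supported in $D$ can be written as
$$F = \sum_i \lambda_i \, c_i(F) \, e_i \quad \mbox{with} \quad |c_i(F)| \leq \|F\|_{{\rm C}^N}.$$
\end{lem}

\begin{proof}
A finite partition of unity reduces us to the case where $D$ lies in the interior of a cube in a chart. Expand $F$ in Fourier series on this cube and multiply by a fixed cutoff function equal to $1$ on $D$. The coefficient at frequency $m$ is at most a constant times $(1 + |m|)^{-N} \|F\|_{{\rm C}^N}$.
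\end{proof}

\subsection{Normal functionals on boundary crossed products}

Put $P = \LL^\infty(\Omega)$ and $M = P \rtimes \Gamma$, with its canonical trace $\tau$. We write $x = \sum_{h \in \Gamma} x_h u_h$ for the Fourier expansion of $x \in \LL^2(M)$, and $M_0 \subset M$ for the $\ast$-algebra of finite sums with $x_h \in P$. A function $\phi \in \ell^\infty(\Gamma)$ acts on $\LL^2(M)$ as the {\em multiplier}
$$\phi[x] = \sum_{h \in \Gamma} \phi(h) x_h u_h.$$
This operator has norm $\|\phi\|_\infty$, is $P$-bimodular and preserves $M_0$.

For $Y \in \{X, \cF\}$, let $B_Y$ be the full C$^*$-crossed product $({\rm C}(Y) \otimes P) \rtimes \Gamma$. It contains $M_0$, and $f u_h = u_h (f \circ h)$ for $f \in {\rm C}(Y)$. The trace $\tau$ extends to a state on the closure $\overline{M_0} \subset B_Y$, whose GNS representation generates $M$. Let $z \in \overline{M_0}{}^{**} \subset B_Y^{**}$ be the central projection of $\overline{M_0}{}^{**}$ that supports this representation. We identify $M$ with $z \overline{M_0}{}^{**}$, so that $M$ is a unital von Neumann subalgebra of
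$$\cN_Y = z B_Y^{**} z.$$

We call a positive functional $\varphi$ on $B_Y$ {\em normal} if its restriction to $M_0$ extends to a normal functional on $M$. This means that $\varphi(1 - z) = 0$, so these functionals are exactly the normal positive functionals on $\cN_Y$. For $a \in M$, put $a \cdot \varphi = \varphi(a^* \, \cdot \, a)$. If $Q \subset M$ is a von Neumann subalgebra, we say that $\varphi$ is $Q$-{\em central} if it is normal and $v \cdot \varphi = \varphi$ for all $v \in \cU(Q)$. A functional that is central for two subalgebras is central for the von Neumann algebra they generate.

A vector $\eta$ in a representation of $B_Y$ is {\em subtracial} if $\|y \eta\| \leq \|y\|_2$ for all $y \in M_0$, and {\em tracial} if equality always holds. In that case $z \eta = \eta$, and the same inequality or equality holds for $y \in M$, acting through $B_Y^{**}$. If $\eta$ is subtracial, then so is $a \eta$ for every contraction $a \in M$. Moreover, for every vector $\theta$ in the same representation,
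\begin{equation}\label{pairing}
|\langle y \theta, \eta \rangle| = |\langle \theta, y^* \eta \rangle| \leq \|y\|_2 \, \|\theta\|, \quad \forall y \in M_0.
\end{equation}

\begin{lem}\label{central}
The following hold.
\begin{enumerate}
\item If $Q \subset M$ is a subfactor and $B_\cF$ has a nonzero $Q$-central functional, then $Q$ is amenable.
\item There is no nonzero $M$-central functional on $B_X$.
\end{enumerate}
\end{lem}

\begin{proof}
$(1)$ The space $\cF$ is the quotient of $G$ by a closed amenable subgroup. Hence $\Gamma \curvearrowright \cF$ is amenable and $B_\cF$ is nuclear \cite[Theorems 5.4.1 and 4.3.4]{BO}. It follows that $\cN_\cF$ is injective. Let $e \in \cN_\cF$ be the support of a nonzero $Q$-central functional $\varphi$. Then $e$ commutes with $Q$, and $Q e$ lies in the centralizer of the faithful functional $\varphi$ on $e \cN_\cF e$. So there is a conditional expectation from $e \cN_\cF e$ onto $Q e \cong Q$, and $Q$ is injective.

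$(2)$ Its restriction to ${\rm C}(X)$ would be a nonzero finite $\Gamma$-invariant measure, contrary to Lemma \ref{contraction}.
\end{proof}

\begin{lem}\label{fixed}
Let $Q_1, Q_2 \subset M$ be commuting von Neumann subalgebras. Let $\varphi, \varphi'$ be normal positive functionals on $B_Y$ such that $\varphi$ is $Q_2$-central. Assume that there is $\kappa > 0$ with
$$(v \cdot \varphi)(b^2) + \varphi'((1 - b)^2) \geq \kappa$$
for all $v \in \cU(Q_1)$ and all selfadjoint contractions $b \in B_Y$. Then $B_Y$ has a nonzero $(Q_1 \vee Q_2)$-central functional.
\end{lem}

\begin{proof}
By Kaplansky's density theorem, the inequality also holds when $b$ is a projection of $\cN_Y$. Taking for $b$ the support of the negative part of $v \cdot \varphi - \varphi'$, we get
$$\varphi(1) + \varphi'(1) - \|v \cdot \varphi - \varphi'\| \geq 2 \kappa.$$
Denote by $\xi_\psi$ the vector representing a normal positive functional $\psi$ in the positive cone of the standard form of $\cN_Y$, and by $J$ the modular conjugation. The Powers--St{\o}rmer inequality $\|\xi_\psi - \xi_{\psi'}\|^2 \leq \|\psi - \psi'\|$ (see \cite{haagerup}) gives $\langle \xi_{v \cdot \varphi}, \xi_{\varphi'} \rangle \geq \kappa$ for all $v \in \cU(Q_1)$.

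The group $\cU(M)$ acts on the standard form by the unitaries $v J v J$, and $v J v J \xi_\varphi = \xi_{v \cdot \varphi}$. The closed convex hull of the $\cU(Q_1)$-orbit of $\xi_\varphi$ does not contain $0$ and is fixed pointwise by $\cU(Q_2)$. Its element of minimal norm is also fixed by $\cU(Q_1)$, and defines the desired functional.
\end{proof}

\subsection{The boundary functional of a bounded sequence}

Fix a free ultrafilter $\omega$ on $\N$ and let $\cH$ be the Hilbert space ultrapower of $\LL^2(M)$. The left and right actions of $M$ and the multipliers all extend to $\cH$. A sequence $x = (x_n)$ of contractions in $M$ defines a vector of $\cH$, still denoted by $x$, and we have $\|a x\| \leq \|a\|_2$ and $\|x a\| \leq \|a\|_2$ for all $a \in M$.

We say that $x$ is {\em weakly null} if every Fourier coefficient of $x_n$ tends to $0$ in $\|\cdot\|_2$. Then $x^*$ and $v x$ are weakly null too, for every $v \in \cU(M)$. Since $P$ is abelian, every ${\rm II_1}$ subfactor of $M$ contains a weakly null sequence of unitaries by \cite[Corollary 2.3]{popa-malleable}.

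Put $r_X = \alpha$ and $r_\cF = \min(\alpha, \beta)$. For $Y \in \{X, \cF\}$, let $E_Y$ be the projection on $\cH$ obtained as the decreasing limit of the multipliers $1_{\{r_Y > t\}}$ as $t \to \infty$. It commutes with all multipliers and with the left and right actions of $M_0$. A multiplier that tends to $0$ as $r_Y \to \infty$ vanishes on $E_Y \cH$. If $x$ is a weakly null sequence of unitaries, then (\ref{singular}) gives
\begin{equation}\label{half}
\|E_X x\|^2 + \|E_X x^*\|^2 \geq 1.
\end{equation}

For $f \in {\rm C}(X)$, define multipliers by $f^\pm(h) = f(h^\pm)$. By Lemma \ref{equivariance}, the map $f \mapsto f^+$ and the left action of $M_0$ define a representation $\pi_X$ of $B_X$ on $E_X \cH$. This representation commutes with the right action of $M_0$ and with all the multipliers $f^-$. Using $h^\cF$ in place of $h^+$, we get a representation $\pi_\cF$ of $B_\cF$ on $E_\cF \cH$ that commutes with the right action of $M_0$. To a sequence of contractions $x$ we attach the positive functional
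$$\varphi^Y_x(b) = \langle \pi_Y(b) E_Y x, E_Y x \rangle, \quad b \in B_Y.$$
It is normal, because the vector $E_Y x$ is subtracial.

\begin{lem}\label{translation}
Let $x$ be a sequence of contractions in $M$ and let $v \in \cU(M)$. Then
$$\varphi^Y_{v x} = v \cdot \varphi^Y_x, \qquad \varphi^Y_{x v} = \varphi^Y_x, \qquad \langle f^-[E_X v x], v x \rangle = \langle f^-[E_X x], x \rangle$$
for every nonnegative $f \in {\rm C}(X)$. In particular, if all the $x_n$ commute with $Q$, then $\varphi^Y_x$ is $Q$-central.
\end{lem}

\begin{proof}
Choose contractions $a_i \in M_0$ with $\|a_i - v\|_2 \to 0$. Then $a_i x \to v x$ and $x a_i \to x v$ in $\cH$. The first identity is the limit of $\varphi^Y_{a_i x} = a_i \cdot \varphi^Y_x$. Right multiplication by $a_i$ is a contraction commuting with $\pi_Y$, so $\varphi^Y_{x a_i} \leq \varphi^Y_x$ and hence $\varphi^Y_{x v} \leq \varphi^Y_x$. Applying this to $x v$ and $v^*$ gives the reverse inequality. The third identity is proved like the second one, since left multiplication by $a_i$ commutes with the positive operator $f^- E_X$.
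\end{proof}

\section{Asymptotic orthogonality near a wall}

Let $S$ be the unit sphere of $\End(V)$. For $h \in G$, put
$$\bar h = |h|^{-1} h \in S \quad \mbox{and} \quad \hat h = |h|^{-1/2} h^{-1} \in \End(V).$$
By (\ref{singular}), we have $\beta(h)/\sqrt 3 \leq |\hat h|^2 \leq 3 \beta(h)$. Thus $\hat h$ stays bounded exactly when $h$ stays near the wall $\beta = 1$.

\begin{df}\label{transverse}
A {\em transverse pair} $(\chi, f)$ consists of a smooth function $f : X \to [0, 1]$ and a function $\chi : \Gamma \to [0, 1]$ such that:
\begin{itemize}
\item $\chi(h) = F(\bar h, \hat h)$ for some smooth compactly supported function $F$ on $S \times \End(V)$;
\item there is $\varepsilon_0 > 0$ with $|\langle \xi, h^- \rangle| \geq \varepsilon_0$ whenever $\xi \in \supp f$ and $\chi(h) \neq 0$.
\end{itemize}
\end{df}

For such a pair, $\beta$ is bounded on the support of $\chi$, so this support meets every set $\{\alpha \leq t\}$ in a finite set. Therefore $\chi[x] \in E_X \cH$ for every weakly null sequence $x$.

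The next theorem says that the product $x \eta$ begins, in a definite proportion, like $x$. More precisely, no $b \in B_X$ can be close to $0$ on $\chi[x]$ and close to $1$ on $x \eta$.

\begin{theo}\label{theorem-AO}
Let $(\chi, f)$ be a transverse pair. There is $K \geq 1$ with the following property. For every tracial vector $\eta$ in a representation of $B_X$, every weakly null sequence $x = (x_n)$ of contractions in $M$ and every $b \in B_X$, we have
$$\langle \chi[x], x \rangle \leq \|\eta - f \eta\| + \|\pi_X(b) \chi[x]\| + K \lim_{n \to \omega} \|(1 - b^*) x_n \eta\|.$$
\end{theo}

\begin{proof}
Put $U = \supp f$ and $\Sigma = \{h \in \Gamma : \chi(h) \neq 0\}$. In Steps \ref{step1} and \ref{step2}, the symbols $\lesssim$ and $\asymp$ refer to constants that depend only on the transverse pair. For $h \in \Sigma$ and a unit vector $\xi \in U$, Definition \ref{transverse} and (\ref{singular}) give
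\begin{equation}\label{wall}
|h \xi| \asymp |h|, \qquad |h^{-1}| \lesssim |h|^{1/2}, \qquad s_2(h) \lesssim |h|^{-1/2}.
\end{equation}
Let $\Gamma_+$ be the set of $w \in \Gamma$ such that $U \cap w^{-1} U \neq \emptyset$ and $w = k^{-1} h$ for some $k, h \in \Sigma$ with $|h| \geq |k|$. The first step expresses the nesting of the shadows $h U$.

\begin{step}\label{step1}
For all $w \in \Gamma_+$, all unit vectors $\xi \in U \cap w^{-1} U$ and all $g \in \Sigma$, we have
$$|\hat w| \lesssim 1, \qquad |\bar w \xi| \gtrsim 1, \qquad |\bar g \bar w| \gtrsim 1.$$
\end{step}

\begin{proof}[Proof of Step \ref{step1}]
Write $w = k^{-1} h$ as above and put $t = |h|/|k| \geq 1$. The unit vector $\xi' = w \xi / |w \xi|$ lies in $U$, and $|h \xi| = |w \xi| \, |k \xi'|$. By (\ref{wall}), $|w \xi| \asymp t$. For $\zeta \perp h^-$, we have
$$|w \zeta| \leq |k^{-1}| \, s_2(h) \, |\zeta| \lesssim t^{-1/2} |\zeta|.$$
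Every unit vector of $V$ has the form $a \xi + \zeta$ with $\zeta \perp h^-$, $|a| \leq 1/\varepsilon_0$ and $|\zeta| \leq 1 + 1/\varepsilon_0$. Hence $|w| \lesssim t + t^{-1/2}$. This computation did not use $t \geq 1$, so we may exchange $(h, \xi)$ with $(k, \xi')$ and get $|w^{-1}| \lesssim t^{-1} + t^{1/2}$.

As $t \geq 1$, we conclude that $|w| \asymp |w \xi| \asymp t$ and $|w^{-1}| \lesssim t^{1/2}$. This gives the first two estimates. Finally, $|g w| \geq |g w \xi| = |w \xi| \, |g \xi'| \gtrsim |g| \, |w|$.
\end{proof}

\begin{step}\label{step2}
There is $K \geq 1$ such that $\|\chi[y] f \eta\| \leq K$ for every contraction $y \in M_0$ and every subtracial vector $\eta$.
\end{step}

\begin{proof}[Proof of Step \ref{step2}]
For $w \in \Gamma$, put $f_w(\xi) = f(\xi) f(w \xi)$, so that $f u_w f = u_w f_w$. Expanding $\chi[y]^* \chi[y]$ in Fourier series, we get the finite sum $\|\chi[y] f \eta\|^2 = \sum_w T_w$, where
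$$T_w = \sum_{k \in \Gamma} \chi(k) \chi(k w) \, \langle (y_k u_k)^* (y_{k w} u_{k w}) f_w \eta, \eta \rangle.$$
We have $T_{w^{-1}} = \overline{T_w}$ because $\chi[y]^* \chi[y]$ is selfadjoint, and $T_w = 0$ unless $w$ or $w^{-1}$ belongs to $\Gamma_+$. It thus suffices to bound $\sum_{w \in \Gamma_+} |T_w|$.

By Step \ref{step1}, there is a smooth function $\rho : \R \to [0, 1]$ that vanishes near $0$ and equals $1$ at all the values $|\bar w \xi|$ and $|\bar g \bar w|$ occurring there. For $w \in \Gamma_+$ we then have
$$f_w(\xi) = f(\xi) \, \rho(|\bar w \xi|) \, f(\bar w \xi) \quad \mbox{and} \quad \chi(k) \chi(k w) = F_w(\bar k, \hat k)$$
for all $\xi \in X$ and all $k \in \Gamma$, where
$$F_w(A, A') = F(A, A') \, \rho(|A \bar w|) \, F\left( \frac{A \bar w}{|A \bar w|}, \frac{\hat w A'}{|A \bar w|^{1/2}} \right).$$
Thanks to the factor $\rho$, these formulas define functions that are jointly smooth in their variables and in the parameter $(\bar w, \hat w) \in S \times \End(V)$. By Step \ref{step1}, this parameter stays in a compact set. So the families $(F_w)_{w \in \Gamma_+}$ and $(f_w)_{w \in \Gamma_+}$ are bounded in every ${\rm C}^N$-norm, and each is supported in a fixed compact set. Lemma \ref{expansion} yields expansions
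$$\chi(k) \chi(k w) = \sum_i \lambda_i \, c_i(w) \, p_i(k) \quad \mbox{and} \quad f_w = \sum_j \lambda_j' \, c_j'(w) \, e_j,$$
valid for $w \in \Gamma_+$. Here $(\lambda_i)$ and $(\lambda_j')$ are summable, $|c_i(w)|, |c_j'(w)| \lesssim 1$, and $p_i \in \ell^\infty(\Gamma)$ and $e_j \in {\rm C}(X)$ are bounded by $1$.

Put $y^{(i)} = \overline{p_i}[y]^* \, y \in M_0$. Since $y$ is a contraction, $\|y^{(i)}\|_2 \leq 1$. The term of index $w$ in its Fourier expansion is $y^{(i)}_w u_w = \sum_k p_i(k) (y_k u_k)^* (y_{k w} u_{k w})$. Therefore
$$\sum_{w \in \Gamma_+} |T_w| \lesssim \sum_{i, j} \lambda_i \lambda_j' \sum_{w \in \Gamma} |\langle y^{(i)}_w u_w e_j \eta, \eta \rangle|.$$
For fixed $i$ and $j$, the inner sum equals $\langle \sigma[y^{(i)}] e_j \eta, \eta \rangle$ for some function $\sigma$ of modulus one on $\Gamma$. By (\ref{pairing}), it is at most $\|y^{(i)}\|_2 \|e_j \eta\| \leq 1$.
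\end{proof}

We now fix $\eta$, $x$ and $b$ as in the statement. By Kaplansky's density theorem, we may assume that $x_n \in M_0$ for all $n$. The inequality to be proved is continuous in $b$, so we may also assume that $b = \sum_j m_j \phi_j$ is a finite sum with $m_j \in M_0$ and $\phi_j \in {\rm C}^\infty(X)$. Put
$$\theta_n = \chi[x_n] f \eta.$$

\begin{step}\label{step3}
We have $\lim_{n \to \omega} |\langle b \theta_n, x_n \eta \rangle| \leq \|\pi_X(b) \chi[x]\|$.
\end{step}

\begin{proof}[Proof of Step \ref{step3}]
Let $\phi \in {\rm C}^\infty(X)$ and $h \in \Sigma$. The operator $R_h = s_1(h)^{-1} h - \langle \, \cdot \, , h^- \rangle h^+$ has norm $1/\alpha(h) \leq 1$ and its range is orthogonal to $h^+$. For $\xi \in U$, the point $h \xi \in X$ is spanned by
$$h^+ + \frac{R_h \xi}{\langle \xi, h^- \rangle},$$
and the denominator has modulus at least $\varepsilon_0$. It follows that the function
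$$D_h(\xi) = (\phi(h \xi) - \phi(h^+)) f(\xi)$$
satisfies $\|D_h\|_{{\rm C}^N} \leq C/\alpha(h)$, where $N = \dim X + 1$ and $C$ does not depend on $h \in \Sigma$. By Lemma \ref{expansion}, $D_h = \sum_i \lambda_i d_i(h) e_i$ with $|d_i(h)| \leq C/\alpha(h)$. Extend $d_i$ by $0$ outside $\Sigma$. For every $y \in M_0$ supported in $\Sigma$, we obtain the following identity in $B_X$:
$$\phi \, y \, f - \phi^+[y] \, f = \sum_{h \in \Sigma} y_h u_h D_h = \sum_i \lambda_i \, d_i[y] \, e_i.$$

Apply this to $\phi = \phi_j$ and $y = \chi[x_n]$. We have $\|d_i[y]\|_2 \leq C \|(\chi/\alpha)[x_n]\|_2$, which tends to $0$ along $\omega$ because $\chi[x] \in E_X \cH$. Up to the factor $\|m_j\|$, the vector $m_j^* x_n \eta$ is subtracial. So (\ref{pairing}) gives
$$\lim_{n \to \omega} \Big| \langle b \theta_n, x_n \eta \rangle - \Big\langle \Big( \sum_j m_j \, (\phi_j^+ \chi)[x_n] \Big) f \eta, x_n \eta \Big\rangle \Big| = 0.$$
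By (\ref{pairing}) again, the second inner product is bounded by $\|\sum_j m_j \, (\phi_j^+ \chi)[x_n]\|_2$. Along $\omega$, this tends to $\|\pi_X(b) \chi[x]\|$.
\end{proof}

Since $\eta$ is tracial, $\langle \chi[x_n] \eta, x_n \eta \rangle = \langle \chi[x_n], x_n \rangle$. By (\ref{pairing}), this number differs from $\langle \theta_n, x_n \eta \rangle$ by at most $\|\eta - f \eta\|$. Finally,
$$\langle \theta_n, x_n \eta \rangle = \langle b \theta_n, x_n \eta \rangle + \langle \theta_n, (1 - b^*) x_n \eta \rangle.$$
Step \ref{step3} bounds the first term and Step \ref{step2} bounds the second one. The theorem follows.
\end{proof}

\section{Proofs of the Theorem and of the Corollary}

\begin{proof}[Proof of the Theorem]
Assume by contradiction that $M = M_1 \ovt M_2$, where $M_1$ and $M_2$ are ${\rm II_1}$ factors. By Lemma \ref{contraction}, $\Gamma$ is nonamenable, hence so is $M$. We may therefore assume that $M_2$ is nonamenable.

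\begin{claim}\label{claim1}
For every $\varepsilon > 0$, there is $R \geq 1$ such that $\|1_{\{r_\cF > R\}}[u]\|_2 \leq \varepsilon$ for all $u \in \cU(M_1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
Otherwise, there is a sequence $y = (y_n)$ in $\cU(M_1)$ with $\|1_{\{r_\cF > n\}}[y_n]\|_2 > \varepsilon$ for all $n$. Then $\|E_\cF y\| \geq \varepsilon$. By Lemma \ref{translation}, $\varphi_y^\cF$ is a nonzero $M_2$-central functional on $B_\cF$. This contradicts Lemma \ref{central} $(1)$.
\end{proof}

\begin{claim}\label{claim2}
There is an $M_1$-central state $\psi$ on $B_X$ whose restriction to $M$ is $\tau$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim2}]
By (\ref{half}), there is a sequence $y$ in $\cU(M_2)$ with $E_X y \neq 0$. The functional $\varphi_y^X$ is nonzero and $M_1$-central, and it is dominated by $\tau$ on $M$. Its restriction to $M$ is thus $\tau(a \, \cdot \,)$ for some nonzero positive $a \in M_1' \cap M = M_2$. As $M_2$ is a finite factor, there are finitely many $t_i \in M_2$ with $\sum_i t_i a t_i^* = 1$. Take $\psi = \sum_i t_i \cdot \varphi_y^X$.
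\end{proof}

Let $\zeta$ be the cyclic vector in the GNS representation of $\psi$. It is tracial. Using (\ref{half}) once more, fix a weakly null sequence $x = (x_n)$ in $\cU(M_1)$ with $E_X x \neq 0$. The functional $\varphi = \varphi_x^X$ is $M_2$-central. We will show that it satisfies the assumption of Lemma \ref{fixed}.

We first construct a transverse pair. Define a nonzero positive measure $\mu$ on $X$ by
$$\int_X \phi \, {\rm d}\mu = \langle \phi^-[E_X x], x \rangle, \quad \phi \in {\rm C}(X).$$
Choose $q \in \supp \mu$, and let $p \in X$ be given by Lemma \ref{contraction}. Since $\langle p, q \rangle \neq 0$, there are smooth functions $f, f_0 : X \to [0, 1]$, equal to $1$ near $p$ and near $q$ respectively, such that $|\langle \xi, \xi' \rangle|$ is bounded away from $0$ for $\xi \in \supp f$ and $\xi' \in \supp f_0$. Put
$$c = \int_X f_0 \, {\rm d}\mu > 0 \quad \mbox{and} \quad \varepsilon = c/8,$$
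and let $R$ be given by Claim \ref{claim1}.

Let $\rho : \R \to [0, 1]$ be smooth, with $\rho = 0$ on $[0, 3/4]$ and $\rho(1) = 1$. If $A \in S$ and $s_1(A) > 1/\sqrt 2$, then $s_1(A)$ is a simple singular value. Hence $F_1(A) = \rho(s_1(A)) f_0(A^-)$ defines a smooth function on $S$. Let $F_2 : \End(V) \to [0, 1]$ be smooth and compactly supported, with $F_2(A') = 1$ when $|A'|^2 \leq 3R$. Put
$$\chi(h) = F_1(\bar h) F_2(\hat h).$$
Then $(\chi, f)$ is a transverse pair. Let $K$ be the constant of Theorem \ref{theorem-AO}.

\begin{claim}\label{claim3}
For all $v \in \cU(M_1)$ and all selfadjoint contractions $b \in B_X$, we have
$$\langle \chi[v x], v x \rangle \geq c - \varepsilon \quad \mbox{and} \quad \|\pi_X(b) \chi[v x]\| \leq (v \cdot \varphi)(b^2)^{1/2} + \varepsilon.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim3}]
The sequence $v x$ is weakly null, so $\chi[v x] = \chi[E_X v x]$. We have $F_1(\bar h) - f_0(h^-) \to 0$ as $\alpha(h) \to \infty$, and $F_2(\hat h) = 1$ when $\beta(h) \leq R$. Since $E_X \leq 1_{\{\alpha > R\}}$ and $v x_n \in \cU(M_1)$, Claim \ref{claim1} yields
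$$\|\chi[v x] - f_0^-[E_X v x]\| \leq \|1_{\{r_\cF > R\}}[v x]\| \leq \varepsilon.$$
By Lemma \ref{translation}, $\langle f_0^-[E_X v x], v x \rangle = c$, which gives the first inequality. The contraction $f_0^-$ commutes with $\pi_X(b)$, so
$$\|\pi_X(b) f_0^-[E_X v x]\|^2 \leq \varphi_{v x}^X(b^2) = (v \cdot \varphi)(b^2).$$
This gives the second inequality.
\end{proof}

Apply Lemma \ref{contraction} to the probability measure defined by $\psi$ on $X$. We obtain $\gamma \in \Gamma$ such that the tracial vector $\eta = u_\gamma \zeta$ satisfies
\begin{equation}\label{support}
\|\eta - f \eta\| \leq \varepsilon.
\end{equation}
The tensor product decomposition now lets us move $M_1$ across $u_\gamma$.

\begin{claim}\label{claim4}
There is a normal positive functional $\varphi'$ on $B_X$ such that
$$\|(1 - b) u \eta\| \leq \varphi'((1 - b)^2)^{1/2} + \varepsilon/K$$
for all $u \in \cU(M_1)$ and all selfadjoint contractions $b \in B_X$.
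\end{claim}

\begin{proof}[Proof of Claim \ref{claim4}]
Choose $a_1, \dots, a_l \in M_2$ and $w_1, \dots, w_l \in \cU(M_1)$ such that $\|u_\gamma - \sum_i a_i w_i\|_2 \leq \varepsilon/(2K)$. As $u$ commutes with the $a_i$ and $\zeta$ is tracial,
$$\Big\| u \eta - \sum_{i = 1}^l a_i \, u w_i \zeta \Big\| \leq \frac{\varepsilon}{2K}.$$
Since $\psi$ is $M_1$-central, we have $\|(1 - b) a_i \, u w_i \zeta\|^2 = (a_i \cdot \psi)((1 - b)^2)$. By the Cauchy--Schwarz inequality and the bound $\|1 - b\| \leq 2$, we may take $\varphi' = l \sum_i a_i \cdot \psi$.
\end{proof}

Let $v \in \cU(M_1)$ and let $b \in B_X$ be a selfadjoint contraction. Apply Theorem \ref{theorem-AO} to the vector $\eta$ and the sequence $v x$. Together with (\ref{support}) and Claims \ref{claim3} and \ref{claim4}, it gives
$$c - \varepsilon \leq (v \cdot \varphi)(b^2)^{1/2} + K \, \varphi'((1 - b)^2)^{1/2} + 3 \varepsilon.$$
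Since $\varepsilon = c/8$, the Cauchy--Schwarz inequality yields
$$(v \cdot \varphi)(b^2) + \varphi'((1 - b)^2) \geq \frac{c^2}{4 (1 + K^2)}.$$
None of $c$, $K$ and $\varphi'$ depends on $v$ or $b$. By Lemma \ref{fixed}, $B_X$ has a nonzero functional that is central for $M_1 \vee M_2 = M$. This contradicts Lemma \ref{central} $(2)$.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Borel's density theorem (see \cite{furstenberg}), $\Gamma$ and its finite index subgroups are Zariski dense. An element of $\Gamma$ with finite conjugacy class commutes with a finite index subgroup. It is therefore central in $\SL_3(\R)$, hence trivial. So $\Gamma$ is icc and $\LL(\Gamma)$ is a ${\rm II_1}$ factor. The crossed product by a free ergodic action is also a ${\rm II_1}$ factor. Both are prime by the theorem. Finally, if $M$ is one of these factors and $M^t \cong M_1 \ovt M_2$ with $M_1$ and $M_2$ of type ${\rm II_1}$, then $M \cong M_1^{1/t} \ovt M_2$, which is impossible.
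\end{proof}

\end{document}
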